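# A proof of the ODE/IM correspondence for the excited states of quantum KdV

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bazhanov, Lukyanov and Zamolodchikov that the spectrum of quantum KdV is described by Schrödinger operators with "monster" potentials. At every level of a Virasoro Verma module, the eigenvalues of all local integrals of motion are the WKB coefficients of these operators. For $c<-2$, the eigenvalues of the $Q$-operator are their spectral determinants.

## 1. Introduction

Grunspan [G] quantized the Drinfeld–Sokolov correspondence on the lattice and left the continuous quantum case open. A central problem in that case is to find the spectrum of the commuting Hamiltonians. Bazhanov, Lukyanov and Zamolodchikov (BLZ) conjectured an answer in 2003 [BLZ3]. Feigin and Frenkel [FF2] interpreted it as an identification of the spectrum with a space of affine opers, which are operators of Drinfeld–Sokolov type. We prove the conjecture.

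### 1.1 Statements

Fix $\alpha\in\mathbb C\setminus\mathbb Q_{\le0}$ and put
$$M=2\alpha+2,\qquad \mu=\frac{1+\alpha}{2\alpha},\qquad c=1-\frac{6\alpha^2}{1+\alpha},\qquad \Delta=\frac{L^2-\alpha^2}{2M}.$$
This covers every central charge except $c=1$ and a countable set of values $c\ge25$.

The **quantum KdV Hamiltonians** $I_{2k-1}$, $k\ge1$, are the commuting zero modes on the cylinder of Virasoro fields $T^k+\cdots$ of weight $2k$. They exist for generic $c$ by [FF1]. They exist for all $c$, depend continuously on $c$, and have the KdV Hamiltonians as classical limits by [Zha]. One has $I_1=L_0-c/24$, and on a highest weight vector
$$I_3=I_1^2-I_1/6+c/1440.\tag{1}$$

For a monic polynomial $\tau=\prod_{j=1}^N(z-z_j)$ let
$$V_{L,\tau}=x^{2\alpha}+\frac{L^2-\frac14}{x^2}-2\partial_x^2\log\tau(x^M).$$
A potential $V$ is *monodromy-free* if, for all $E$, all solutions of $-\psi''+V\psi=E\psi$ are meromorphic at its poles $x\ne0$. By [DG], this means that at each pole $V=d(d+1)y^{-2}+\cdots$, with $d\in\mathbb N$ and no terms $y^{-1},y,\dots,y^{2d-1}$.

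If $V_{L,\tau}$ is monodromy-free and $\tau(0)\neq0$, we call $\tau$ a **monster of level $N$**. Multiple roots are allowed. For simple roots, the condition is the algebraic system of [BLZ3].

Let $K(x,s)=(4\pi s)^{-1/2}(1-sV+\cdots)$ be the formal diagonal heat kernel of $-\partial^2+V_{L,\tau}$. Put $X=s/x^2$ and $Y=sx^{2\alpha}$, and expand at $x^M=\infty$:
$$f:=\sqrt{4\pi}\,xK=X^{-1/2}e^{-Y}\sum_{k\ge0}\sum_if_{ki}X^kY^i.$$
Each inner sum is finite. With $(a)_i=\Gamma(a+i)/\Gamma(a)$, define
$$\Phi_k(f)=\sum_if_{ki}\Big(\frac{1-2k}{2\alpha}\Big)_i,\qquad W_{2k-1}(L,\tau)=\frac{(-1)^kk!}{(2M)^k}\Phi_k(f).$$
Up to normalization, $\Phi_k(f)$ is the coefficient of $s^{(2k-1)\mu}$ in the heat trace $\int K\,dx$. Thus the $W_{2k-1}$ are the large-$E$ **WKB coefficients** of the logarithm of the spectral determinant, normalized as in [BLZ3].

**Theorem 1.** Let $N\ge0$, and consider level $N$ of the Verma module with parameters $(c,\Delta)$.

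(a) For all but finitely many $\Delta$, the number of monsters of level $N$ equals the number of partitions of $N$, and the $I_{2k-1}$ have simple joint spectrum. There is a bijection $\tau\mapsto\mathbb Cv_\tau$ from monsters to joint eigenlines with
$$I_{2k-1}v_\tau=W_{2k-1}(L,\tau)\,v_\tau\qquad\text{for all }k\ge1.$$

(b) For every $\Delta$, each joint eigenvalue equals $(W_{2k-1}(L,\tau))_k$ for a unique monic $\tau$ of degree $N$, and $V_{L,\tau}$ is monodromy-free. Every monster of level $N$ arises in this way.

Now let $\alpha>1$, so that $c<-2$. This is the range in which the BLZ operators are given by convergent integrals. Put $g=2/M$ and $p=L/M$. Let $\mathbf T(\zeta)$ and $\mathbf A_+(\zeta)$ be the transfer matrix and the normalized $Q$-operator of [BLZ1] on the Fock module $\mathcal F_p$. Let $C_\tau(E)$ and $D_\tau(E)$ be the Stokes multiplier and the spectral determinant of $V_{L,\tau}$. All four are recalled in §5.

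**Theorem 2.** Let $\alpha>1$ and $E=M^{2-2g}\Gamma(1-g)^2\zeta^2$. On a joint eigenvector with polynomial $\tau$, the eigenvalue of $\mathbf T(\zeta)$ is $C_\tau(E)$. If $\operatorname{Re}p\ge0$, $\tau(0)\ne0$ and $2p+jg\notin\mathbb Z$ for all $j\ge1$, the eigenvalue of $\mathbf A_+(\zeta)$ is $D_\tau(E)$.

### 1.2 Previous results

- The vacuum case of the determinant formula is due to Dorey–Tateo [DT] and BLZ [BLZ2].
- BLZ [BLZ3] checked their conjecture for $I_1,I_3,I_5$ at low levels.
- Conti and Masoero [CM1, CM2] discovered the role of Hermite Wronskians at large $L$. For $\alpha>1$ and large $L$, they matched monsters with solutions of the Bethe equations, conditionally on a technical lemma (see [MR, §1]).
- Masoero and Ruzza [MR] proved completeness at $c=-2$, and the eigenvalue formulas there for the first three Hamiltonians.
- Litvinov [Li] and Feigin–Jimbo–Mukhin [FJM] described the spectrum by different Bethe equations and left the relation to monsters open.

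Our theorems are unconditional. They concern the operators themselves, at all levels and all spins.

### 1.3 Method

At large momentum, quantum KdV is a local deformation of a free fermion. We show that every such deformation is generated by $T\bar T$-type flows, so its spectrum obeys formal Bethe equations (§3). The WKB coefficients obey equations of the same shape (§4). A rigidity argument shows that the two systems coincide (§2). Theorem 2 then follows from Liouville's theorem (§5).

The boost and bilocal flows come from [BBL], and the factorization argument from [SZ]. The use of large momentum follows [CM1], and the use of analyticity in $p$ follows [BLZ2].

## 2. Bethe families and their rigidity

For a partition $\lambda$ let $\mathcal M_\lambda=\{\lambda_i-i+\frac12\}_{i\ge1}$. Define functions $q_a(\lambda,t)$ by
$$\sum_{k\in\mathcal M_\lambda}e^{s(k+t)}=\frac1s+\sum_{a\ge0}q_a\frac{s^a}{a!}.\tag{2}$$
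These shifted power sums are algebraically independent. We have $q_0=t$, $q_1=t^2/2+|\lambda|-1/24$, and $\partial_tq_a=aq_{a-1}$ for $a\ge1$. The number $q_a(\emptyset,0)=B_{a+1}(\frac12)/(a+1)$ vanishes for even $a$ and has sign $(-1)^{(a+1)/2}$ for odd $a$.

Let $R=\mathbb C[q_0,q_1,\dots][[\varepsilon]]$, $P=1/\varepsilon$ and $\nabla=\partial_t-\partial_P$. Define a linear functional by $\langle k^a\rangle_\lambda=q_a(\lambda,0)$. For $Z=u-t+O(\varepsilon)$ in $\mathbb C[u][[\varepsilon]]$, put
$$S_\lambda(f;Z)=\langle f\circ Z^{-1}\rangle_\lambda+\int_{Z(0)}^0f(Z^{-1}(k))\,dk.$$
This is the regularized sum of $f(u)$ over the solutions of $Z(u)\in\mathcal M_\lambda$.

A **Bethe system** is given by constants $\Theta_{ab}$ and the equations
$$Z=u-t+\sum_{a+b\ge1}\Theta_{ab}\varepsilon^{a+b}u^ae_b,\qquad e_0=t,\qquad e_n=S_\lambda(u^n;Z)\quad(n\ge1).\tag{3}$$
Iteration gives a unique solution $e_n=q_n+O(\varepsilon)$ in $R$.

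A sequence $(F_k)_{k\ge1}$ is a **Bethe family** if the following hold for some Bethe system.

- **(B1)** $F_k=2^{-k}P^{2k}+\sum_{d\ge0}f_{kd}P^{2k-1-d}e_d$ with constants $f_{kd}$.
- **(B2)** $\nabla F_k=0$.
- **(B3)** Each $e_n$ is an $\varepsilon$-adic limit of $\mathbb C[\varepsilon^{\pm1}]$-linear combinations of $1,t,F_1,F_2,\dots$.

**Proposition 3.** There is at most one Bethe family with $F_1=P^2/2+Pt+q_1$ and with $F_2=F_1^2-F_1/6+c/1440$ at $\lambda=\emptyset$.

*Proof.* Let $F,F'$ be two such families. Suppose their systems first differ in degree $a+b=l$. Put $\vartheta(u,v)=\sum_{a+b=l}(\Theta-\Theta')_{ab}u^av^b$ and write $[u^av^b]=q_aq_b$. Varying (3) gives
$$e_n-e_n'=\varepsilon^l\delta_n+O(\varepsilon^{l+1}),\qquad \delta_n=-n[u^{n-1}\vartheta].$$

By (B2) and (B3), $\nabla e_n$ is a convergent $\mathbb C[[\varepsilon]]$-linear combination of $1,e_0,e_1,\dots$, and likewise for $e'_n$. The coefficients of the two combinations agree modulo $\varepsilon^l$. Comparing at order $\varepsilon^l$ shows that $\partial_t\delta_n-n\delta_{n-1}$ is affine in the $q_a$.

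Its quadratic part is $-n[u^{n-1}(\partial_u+\partial_v)\vartheta]$. Taking $n>l$ gives $(\partial_u+\partial_v)\vartheta=0$. Hence $\vartheta=\beta(u-v)^l$ with $\beta\ne0$.

Since $F_1=F_1'$, (B1) shows that $\delta_1=-\beta[(u-v)^l]$ is linear in the $q_a$, hence zero. So $l$ is odd.

The values at $\emptyset$ fix the first coefficients of $F_2$, and give
$$\varepsilon\big(F_2-P^4/4-P^3t-3P^2q_1\big)=3e_2+\sum_{d>2}g_d\varepsilon^{d-2}e_d.$$
The same holds for $F_2'$ with constants $g_d'$.

By (B2), $\partial_t$ kills the leading coefficient of $\varepsilon(F_2-F_2')$. It kills no $q_d$, so $g_d=g'_d$ for $d<l+2$. The coefficient of $\varepsilon^l$ is therefore $\gamma q_{l+2}-6\beta[u(u-v)^l]$ for some $\gamma$, and $\partial_t$ kills it. As $\partial_t[u(u-v)^l]=q_{l+1}$, we get $\gamma=6\beta/(l+2)$.

This coefficient must vanish at $(\emptyset,0)$. But there it equals
$$6\beta\Big(\frac{q_{l+2}}{l+2}+\sum_{j\text{ odd}}\binom ljq_jq_{l+1-j}\Big),$$
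and every term in the bracket has sign $(-1)^{(l+3)/2}$. This contradiction shows that $\Theta=\Theta'$.

If now $F_k\neq F_k'$, the leading coefficient of $F_k-F'_k$ is a nonzero multiple of some $q_d$. This contradicts (B2). ∎

## 3. The quantum KdV spectrum is a Bethe family

### 3.1 Setting

Let $\mathsf B$ be the Heisenberg vertex algebra with $J(z)J(w)\sim(z-w)^{-2}$. Write $\partial$ for its translation operator, $\mathsf B_+$ for its positive weight part, and $uv$ for $u_{(-1)}v$. The Lie algebra $\mathfrak g_0=\mathsf B_+/\partial\mathsf B_+$ of local functionals $\int v$ acts on $\mathsf B$ by the derivations $v_{(0)}$. Skew-symmetry gives $\int uv=\int vu$.

On the Fock module with $J_0=t$, the cylinder fields $v(z)=\sum v[m]e^{-mz}$ satisfy the operator products of $\mathsf B$ in the variable $z-w$ [Zhu]. The functional $\int v$ acts by $v[0]$.

Write $J=\psi\psi^*$ with free fermions. Encode derivatives of $\psi$ by powers of $k$, and derivatives of $\psi^*$ by powers of $-l$. Then $\mathsf B_+=\bigoplus_{r\ge1}\mathsf M_r$. Here the *$r$-body* space $\mathsf M_r$ consists of polynomials antisymmetric in $k_1,\dots,k_r$ and in $l_1,\dots,l_r$.

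The functional $\mathsf q_a$ with density $k^a\in\mathsf M_1$ acts on $\mathsf M_r$ as multiplication by
$$\Delta_a=\sum k_i^a-\sum l_i^a.$$
In particular $\mathsf q_1$ acts as $\partial$. On the Fock module, $\mathsf q_a$ is diagonal in the Schur basis with eigenvalues $q_a(\lambda,t)$. Extend the notation linearly by $\mathsf q[\sum f_ak^a]=\sum f_a\mathsf q_a$.

A **hierarchy** is a commuting sequence $Q_n=\mathsf q_n+O(\varepsilon)$ in $\mathfrak g_0[[\varepsilon]]$, $n\ge1$, with components of weight at least $2$. Choose densities $h_n$ by a fixed graded linear section sending $\mathsf q_a$ to $k^a$. Put $Q_0=\mathsf q_0$ and $h_0=J$. Define currents $j_{an}\in\mathsf B_+[[\varepsilon]]$ by
$$Q_nh_a=\partial j_{an}.$$

The $\mathsf q_a$ have simple joint spectrum, so perturbation theory gives eigenvalues $e_n(\lambda,t)$ of the $Q_n$. Write $\langle v\rangle$ for the corresponding diagonal element of $v[0]$.

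The hierarchy has **momentum function** $\pi=\sum_{a\ge1}\pi_au^a=u+O(\varepsilon)$ if $\sum\pi_aQ_a=\mathsf q_1$. In that case $\sum_n\pi_nj_{an}=h_a$.

### 3.2 Bilocal flows

Let $\theta_{ab}=-\theta_{ba}\in\mathbb C\varepsilon^{a+b}$ for $a,b\ge0$. Consider the flow
$$\partial_\rho Q_n=\sum_{a,b}\theta_{ab}\int j_{an}h_b.\tag{4}$$
It is solved order by order in $\rho$, and the solution is polynomial in $\rho$ at each order in $\varepsilon$. Statements that a property is preserved are proved by the same induction on the order in $\rho$.

**Lemma 4.** The flow (4) preserves commutativity and the momentum function. Moreover
$$\partial_\rho e_n=\sum\theta_{ab}\langle j_{an}\rangle e_b.$$

*Proof.* We have $Q_mj_{an}=Q_nj_{am}$, since both sides have the same derivative. Hence
$$[Q_m,\partial_\rho Q_n]=\sum\theta_{ab}\int\big((Q_mj_{an})h_b+j_{an}\partial j_{bm}\big)$$
is symmetric in $m,n$, by integration by parts and antisymmetry of $\theta$. So commutativity is preserved. Also $\sum\pi_n\partial_\rho Q_n=\sum\theta_{ab}\int h_ah_b=0$.

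For the last claim, use
$$[Q_n,h_a[m]h_b[-m]]=-m\big(j_{an}[m]h_b[-m]-h_a[m]j_{bn}[-m]\big).$$
A commutator with $Q_n$ has zero diagonal elements. So the diagonal element of $j_{an}(z)h_b(0)-h_a(z)j_{bn}(0)$ is the constant $\langle j_{an}\rangle e_b-e_a\langle j_{bn}\rangle$. The constant term of its Laurent expansion at $z=0$ is $\langle j_{an}h_b-h_aj_{bn}\rangle$. Now sum against $\theta_{ab}$. ∎

To compute $\langle j_{an}\rangle$ we allow densities that depend on position. The vertex algebra $\mathsf B[x]$ has translation operator $D=\partial+\partial_x$, which is injective on $\mathsf B_+[x]$. Its Lie algebra $\mathfrak g=\mathsf B[x]/D\mathsf B[x]$ is $\mathfrak g_0[x]$ as a vector space. On it $\operatorname{ad}\mathsf q_1=-\partial_x$, so the centralizer of $\mathsf q_1$ is $\mathfrak g_0$.

Give $x^mv$ the degree $\operatorname{wt}v-m$. Densities of degree at least $1$ span a subalgebra $\mathfrak w\subset\mathfrak g$. It preserves $\mathsf B_+[x]$ and does not lower degrees. Let $\mathcal G=\exp(\varepsilon\mathfrak w[[\varepsilon]])$.

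**Lemma 5.** Hierarchies that are $\mathcal G$-conjugate remain so under (4). If they have the same momentum function, they have the same eigenvalues.

*Proof.* Let $Q'=\gamma Q$ with $\gamma\in\mathcal G$. Then $\gamma h_a=h_a'+Dr_a$ with $r_a\in\mathsf B_+[x][[\varepsilon]]$ of degree at least $0$. It follows that $\gamma j_{an}=j'_{an}+Q_n'r_a$. Substituting and integrating by parts gives
$$\gamma(\partial_\rho Q_n)=\partial_\rho Q_n'+[Q_n',A],\qquad A=\sum\theta_{ab}\int r_a\big(h_b'+\tfrac12Dr_b\big)\in\varepsilon\mathfrak w[[\varepsilon]].$$
So conjugacy persists if $\gamma$ evolves by $\partial_\rho\gamma=A\gamma$.

If the momentum functions agree, then $\gamma$ fixes $\mathsf q_1$. Hence $\log\gamma\in\varepsilon\mathfrak g_0[[\varepsilon]]$, and $\gamma$ is implemented on the Fock module. ∎

**Proposition 6.** Let $Q^\theta$ be the hierarchy obtained at $\rho=1$ from $(\mathsf q_n)$. Its eigenvalues solve a Bethe system.

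*Proof.* Let $Q(\pi,\rho)$ be the solution of (4) starting from the free hierarchy $Q_n=\mathsf q[(\pi^{-1})^n]$. It has momentum function $\pi$.

For $\varpi=\sum_{a\ge1}\varpi_au^a=O(\varepsilon)$, consider the *boost flow*
$$\partial_\eta Q_n=-\sum_a\varpi_a\int j_{an}=-[B,Q_n],\qquad B=\sum_a\varpi_a\int xh_a.$$
It acts by $\mathcal G$-conjugation. Since $[B,\mathsf q_1]=\sum\varpi_aQ_a$, it changes the momentum function to $\pi+\eta\varpi$.

For a free hierarchy $\mathsf q[f_n]$ we have $\int j_{an}=\mathsf q[f_af_n']$. So the boost takes $Q(\pi,0)$ to $Q(\pi+\eta\varpi,0)$. By Lemma 5, the boost of $Q(\pi,\rho)$ has the same eigenvalues as $Q(\pi+\eta\varpi,\rho)$. Therefore
$$\langle j_{an}\rangle=-\partial e_n/\partial\pi_a.$$
This also holds for $a=0$ if we put $\pi_0=-t$. Indeed, $j_{0n}\equiv J_{(1)}h_n$ modulo $\partial$, and $J_{(1)}$ generates the shift of $J$ by a constant.

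Lemma 4 now reads $\partial_\rho e_n=-\sum\theta_{ab}e_b\,\partial e_n/\partial\pi_a$. At $\rho=0$ we have $e_n=S_\lambda(u^n;Z)$ with $Z=\sum_{a\ge0}\pi_au^a$.

The $e_n$ with $n\ge1$ are constant along the characteristics $\dot\pi_a=\sum_b\theta_{ab}e_b$, and $e_0=-\pi_0$ is linear in $\rho$. Following a characteristic back from $(u-t,\ \rho=1)$ gives
$$Z=u-t-\sum_{a,b}\big(\theta_{ab}+\tfrac12\theta_{a0}\theta_{0b}\big)u^ae_b,\qquad e_0=t.$$
This has the form (3). ∎

### 3.3 Classification of hierarchies

Give $\varepsilon$ weight $-1$. Call a hierarchy *homogeneous* if $h_n$ has weight $n+1$.

**Proposition 7.** Every homogeneous hierarchy is obtained from some $Q^\theta$ by conjugation in $\exp(\varepsilon\mathfrak g_0[[\varepsilon]])$ and a substitution $Q_n\mapsto Q_n+\sum_{d>n}a_{nd}\varepsilon^{d-n}Q_d$.

*Proof.* Suppose agreement has been reached modulo $\varepsilon^m$. The discrepancies $f_n\in\mathfrak g_0$ at order $\varepsilon^m$ satisfy $\Delta_af_b=\Delta_bf_a$. We treat each summand $\mathsf M_r/\Delta_1\mathsf M_r$ separately. Recall that $\mathsf M_r$ is free of rank one over the polynomial ring in the first $r$ power sums of the $k_i$ and of the $l_i$.

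*Case $r\ge3$.* Here $\Delta_1,\Delta_2,\Delta_3$ are part of a coordinate system. So $f_n=\Delta_nA$ for a single $A$, and a conjugation removes this part.

*Case $r=2$.* Here $(\Delta_1,\Delta_2)$ is the ideal of the diagonal $\{k_1,k_2\}=\{l_1,l_2\}$. So a conjugation removes this part if $f_2$ vanishes on the diagonal.

In general, the restriction of $f_2$ to $l=k$ is symmetric and divisible by $(k_1-k_2)^2$. Add $\varepsilon^m\vartheta$ to $\theta$, where $\vartheta(u,v)=\sum\vartheta_{ab}u^av^b$ is antisymmetric of degree $m$. At $\varepsilon=0$ we have $j_{a2}=(k+l)k^a$. So the two-body part of $Q_2^\theta$, restricted to $l=k$, changes at order $\varepsilon^m$ by
$$\sum\vartheta_{ab}\big(2k_1^{a+1}k_2^b+2k_2^{a+1}k_1^b-(k_1+k_2)(k_1^ak_2^b+k_2^ak_1^b)\big)=2(k_1-k_2)\vartheta(k_1,k_2).$$
A suitable $\vartheta$ therefore cancels the restriction.

*Case $r=1$.* What remains of $f_n$ is a multiple of $\mathsf q_{n+m}$, which the substitution removes. ∎

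**Proposition 8.** The joint eigenvalues of the $I_{2k-1}$ on the Fock module with $J_0=P+t$, expanded at $P=\infty$, form a Bethe family.

*Proof.* Realize $T=\frac12J^2+\kappa\partial J$ with $\kappa^2=\alpha^2/M$. Then $L=\sqrt M(P+t)$. Apply the automorphism $J\mapsto J+P$ and work on the module with $J_0=t$.

Define the *symbol* of a functional by setting all derivatives of $J$ to zero. The symbol of $\mathsf q_a$ is $J^{a+1}/(a+1)$. The symbol of the shifted $I_{2k-1}$ is $(J+P)^{2k}/2^k$.

The functions $(1+y)^i$ with $i=0,1,2,4,\dots,2n$ have nonzero Wronskian at $y=0$. So there is a homogeneous $\mathbb C[\varepsilon^{\pm1}]$-linear combination $Q_n$ of $1,\mathsf q_0,I_1,\dots,I_{2n-1}$ with symbol $J^{n+1}/(n+1)+O(J^{n+2})$. The coefficient of $I_{2n-1}$ in it is nonzero.

The weight spaces of $\mathfrak g_0$ in weights $1,2,3$ are one-dimensional, so $Q_2=\mathsf q_2+O(\varepsilon)$. The leading coefficient of each $Q_n$ therefore commutes with $\mathsf q_2$. Since $\Delta_2$ is injective on $\mathsf M_r/\Delta_1\mathsf M_r$ for $r\ge2$, this coefficient is a multiple of some $\mathsf q_d$. The symbol then forces $Q_n=\mathsf q_n+O(\varepsilon)$.

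Thus $(Q_n)$ is a homogeneous hierarchy. Propositions 6 and 7 give (B1) and (B3). The eigenvalues depend only on $P+t$, which is (B2). ∎

The same argument shows that a functional with zero symbol that commutes with $I_3$ vanishes. Since $I_3$ is even in $J$, every $I_{2k-1}$ is even in $J$.

## 4. Monster potentials

The heat kernel expansion begins
$$K=\frac{e^{-sV}}{\sqrt{4\pi s}}\Big(1-\frac{s^2V''}6+s^3\Big(\frac{V'^2}{12}-\frac{V''''}{60}\Big)+s^4\Big(\frac{V''^2}{40}+\frac{V'V'''}{30}\Big)-\frac{11s^5V'^2V''}{360}+\frac{s^6V'^4}{288}+\cdots\Big),$$
where the omitted terms have at least six derivatives. At infinity,
$$x^2V_{L,\tau}=x^M+L^2-\tfrac14+2MN+\sum_{m\ge1}2M(mM+1)\,x^{-mM}\sum_jz_j^m.$$
Substitution gives, in agreement with [BLZ3],
$$W_1=\frac{L^2}{2M}+N-\frac1{24},\qquad W_3=W_1^2-\frac{W_1}6+\frac c{1440}+\frac\alpha{1+\alpha}\sum z_j.\tag{5}$$

In general, $W_{2m+1}$ is a nonzero constant times $\sum z_j^m$, plus a polynomial in $W_1$ and the lower power sums. Hence the $W$'s determine the potential. For fixed $N$, the coefficients of $\tau$ are polynomials in them.

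### 4.1 Location of the roots

**Lemma 9.** Let $(L,\tau)$ be a monster over the field of Puiseux series, with its non-archimedean absolute value. For each root $z$, put $m=\max(1,|L|^2,|z|)$. Then $|\alpha z-L^2|\le m^{3/4}$.

*Proof.* Use the coordinate $y$ with $x^M=z(1+y)^M$. On the disc $|y|<1$ the potential is $U(y)+\sum_j2(y-y_j)^{-2}$, with poles counted with multiplicity. Here
$$U=L^2(1+y)^{-2}+z(1+y)^{2\alpha}+(\text{a series with integral coefficients}).$$
The absence of a linear term at $y_i$ says that $U'(y_i)=\sum_{y_j\ne y_i}4(y_i-y_j)^{-3}$.

Average these equations over the poles with $|y_i|<m^{-1/4}$. The terms involving two such poles cancel, so the right side is at most $m^{3/4}$ in absolute value. The left side differs from $2(\alpha z-L^2)$ by at most $m^{3/4}$. ∎

Monsters form a constructible set. For each fixed $L\in\mathbb C$ there are finitely many, since a curve of monsters would have an unbounded root.

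Fix $t\in\mathbb C$. Put $L_0=\sqrt MP$, $L=\sqrt M(P+t)$ and $\delta^2=\varepsilon$. Introduce coordinates $r$ and $\xi$ by
$$r^M=\alpha x^M/L_0^2,\qquad r=1+\delta\xi/\sqrt M.$$
After division by a constant, the Schrödinger operator becomes
$$\mathsf H=-L_0^{-2}\partial_r^2+r^{-2}+r^{2\alpha}/\alpha+\cdots=2\mu+\varepsilon(-\partial_\xi^2+\tilde V).\tag{6}$$

Let $\mathcal T=\mathbb C[\xi][[\delta^{1/m}]]$ for some $m$, and let a bar denote reduction at $\delta=0$. By Lemma 9, every algebraic branch of monsters at $P=\infty$ has the form
$$\tilde V=U-2\partial_\xi^2\log\tilde\tau,\qquad U\in\mathcal T,\qquad \bar U=\xi^2+2t,\tag{7}$$
where $\tilde\tau\in\mathcal T$ is a monic polynomial of degree $N$ in $\xi$.

The series $U$ depends on $\tilde\tau$ only through $-2\partial_\xi^2\sum_j\log\frac{r^M-r_j^M}{r-r_j}$, where the $r_j$ are the poles. So the map $\tilde\tau\mapsto U$ is a strict $\delta$-adic contraction.

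The reduction of $\tilde V$ is a limit of monodromy-free potentials, so it is monodromy-free. Oblomkov's theorem [Ob] states that every rational monodromy-free potential with quadratic growth is an iterated Darboux transform of a harmonic oscillator. Hence the reduction of $\tilde\tau$ is proportional to the Wronskian of the Hermite polynomials of degrees
$$j_i=\lambda_i+N-i\qquad(1\le i\le N)$$
for a partition $\lambda$ of $N$.

### 4.2 One branch for each partition

**Lemma 10.** Let $V=U-2\partial^2\log\phi$, where $U,\phi\in\mathcal T$, $\phi$ is a monic polynomial and $\bar U=\xi^2+\text{const}$. Suppose $V$ and $\bar V$ are monodromy-free. Then every eigenfunction $e^{\pm\xi^2/2}\bar f/\bar\phi$ of $-\partial^2+\bar V$, with $\bar f$ a polynomial, lifts to an eigenfunction $e^{\pm\xi^2/2}f/\phi$ of $-\partial^2+V$ with $f\in\mathcal T$. The lift is unique up to a scalar.

*Proof.* Let $H$ be $-\partial^2+V$ conjugated by $e^{\pm\xi^2/2}/\phi$. Put
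$$\mathcal W=\{f\in\mathcal T:H^nf\in\mathcal T\text{ for all }n\}.$$

At a pole $d(d+1)/y^2$, the operator $-\partial^2+V$ sends $y^i$ to $(d+i)(d+1-i)y^{i-2}+\cdots$. It preserves the span of $y^{-d},y^{-d+2},\dots,y^d$ and all higher powers. On any Laurent series outside this span, its iterates produce poles of unbounded order.

This span has codimension $d(d+1)/2$ in the space of series with a pole of order at most $d(d+1)/2$. So $\mathcal W$ has corank $\deg\phi$ in $\mathcal T$. It is saturated because $\phi$ is monic. The same count applies to $\bar V$, so the reduction of $\mathcal W$ is the analogous space for $\bar V$. That space contains $\bar f$.

On it, $\bar H$ is triangular with respect to degree and has distinct diagonal entries. Nondegenerate perturbation theory gives the unique lift. ∎

**Proposition 11.** For each partition $\lambda$ of $N$ there is exactly one branch $\tau_\lambda$ with the above reduction. It has the form
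$$\tilde V=U_0-2\partial^2\log\operatorname{Wr}(\psi_{j_1},\dots,\psi_{j_N}),\tag{8}$$
where $U_0\in\mathbb C[\xi][[\delta]]$, $\bar U_0=\xi^2+2t-2N$, and $\psi_j$ is the $j$-th perturbative eigenfunction of $-\partial^2+U_0$.

*Proof.* Given a branch, undo the $N$ Darboux steps of its reduction one at a time, lifting each by Lemma 10. Darboux steps preserve trivial monodromy. By Weierstrass preparation they also preserve the class of potentials in that lemma. We end with a potential $U_0\in\mathcal T$. Uniqueness of lifts and Crum's formula give (8).

Conversely, (8) assigns to any $U_0$ a monodromy-free potential $U-2\partial^2\log\tilde\tau$. Each step replaces $w^2-w'+E$ by $w^2+w'+E$, where $\bar w=\xi+O(1/\xi)$.

Consider the leading variation of such a step, expanded at $\xi=\infty$. If the potential varies by a term of degree $e\ge0$, then $w$ varies by a term of degree at most $e-1$. So the new potential has the same variation up to $O(\xi^{e-2})$.

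Thus the linearization of $U_0\mapsto U$ is unipotent on $\mathbb C[\xi]$. It follows that $U_0\mapsto U$ is a bijective isometry between the series with the prescribed reductions. Hence $\tilde\tau$ is a non-expanding function of $U$.

Composing with the contraction $\tilde\tau\mapsto U$ from (7) gives a unique fixed point, which is defined over $\mathbb C[[\delta]]$. It is a monster over an extension of $\mathbb C(P)$. It is algebraic because the set of monsters has finite fibres over $L$. ∎

### 4.3 The WKB coefficients form a Bethe family

We compute the heat trace near the bottom of the well in two ways.

**First computation.** Expand the heat kernel of $-\partial_\xi^2+\tilde V$ as $s^{-1/2}e^{-s\xi^2}$ times a series in $s$, $\delta$ and $\xi^{\pm1}$. Integrate termwise by the rule
$$\int\xi^ae^{-s\xi^2}d\xi=\Gamma(\tfrac{a+1}2)s^{-(a+1)/2}\quad(a\text{ even}),\qquad \int\xi^ae^{-s\xi^2}d\xi=0\quad(a\text{ odd}).$$
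This rule kills derivatives. At each order in $\delta$, the coefficient of $s^n$ has degree at most $2n/3+O(1)$ in $\xi$. So the result is a well-defined series $\operatorname{Tr}(s)\in\mathbb C((s))[[\delta]]$.

For the regular potential $U_0$ we have $\operatorname{Tr}(s)=\sum_{j\ge0}e^{-sE_j}$. Indeed, at each order in $\delta$, both sides are the trace of a term of the Duhamel series. The diagonal kernel of that term is Mehler's kernel times a polynomial in $\xi$. The perturbative eigenvalues $E_j$ are polynomial in $j$ at each order.

Now consider a Darboux step from $w^2-w'$ to $w^2+w'$, with heat kernels $K$ and $K^+$. The intertwining relation, restricted to the diagonal, gives
$$2w(K-K^+)+(K+K^+)'=0.$$
Since $\delta\int K=-s\int K\,\delta V$, this says that $K-K^+$ has zero variational derivative in $w$. This has two consequences.

First, the coefficients of $K-K^+$ in $s$ are total derivatives. So the heat coefficients of (8), like those of $U_0$, have total residue zero.

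Second, $\operatorname{Tr}-\operatorname{Tr}^+$ does not depend on $w$. It equals $1$ for $w=\xi$. So a step at energy $E$ subtracts $e^{-sE}$ from the trace.

Write $E_j=2u(k)$ with $k=j+\frac12-N$. Then $u(k)=k+t+O(\delta)$. The levels that survive in (8) are the half-integers $k\notin\mathcal M_\lambda$.

Let $Z=\sum Z_au^a$ be the inverse function of $u(k)$, and put $e_b=S_\lambda(u^b;Z)$ for $b\ge1$. As rational functions of $e^{s/2}$, we have $\sum_{k\notin\mathcal M_\lambda}e^{sk}=-\sum_{k\in\mathcal M_\lambda}e^{sk}$. So (2) and its derivatives in $s$ give
$$\operatorname{Tr}(s)=\int_0^\infty e^{-2su}dZ(u)-S_\lambda(e^{-2su};Z)=\sum_{a\ge0}\frac{a!\,Z_a}{(2s)^a}-\sum_{b\ge1}\frac{(-2s)^b}{b!}e_b.\tag{9}$$

**Second computation.** Now let $s$ be the heat time of $\mathsf H$, and expand in $\delta$ at fixed $r$. Put
$$\sigma=s/r^2=L_0^2X,\qquad Y=sr^{2\alpha}/\alpha,\qquad z=r^M,\qquad \Omega=\sigma^{-1/2}e^{-\sigma-Y}.$$
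Each coefficient of $f=\sqrt{4\pi}\,xK$ is a finite sum $\Omega\sum_j\sigma^j\beta_j(z)$. Here $\beta_j$ is rational, has no finite pole except at $z=1$, and is $O(z^j)$ at infinity.

The form $f\,dr/r$ has zero residue at $r=1$, by the residue statement above. So it has a local primitive $\hat\eta\,\Omega$, where $\hat\eta$ is a Laurent series in $z-1$ with coefficients polynomial in $\sigma$. Let $\eta$ be its principal part. Then $f-r\partial_r(\eta\Omega)$ has no pole, so its coefficients lie in $\mathbb C[\sigma,Y]\Omega$.

Put $\vartheta=s\partial_s$. We have
$$\vartheta=\sigma\partial_\sigma+Y\partial_Y,\qquad r\partial_r=-2\sigma\partial_\sigma+2\alpha Y\partial_Y.$$
Hence $\mathbb C[\sigma,Y]\Omega=\mathbb C[\vartheta,r\partial_r]\Omega$, and therefore
$$f=\mathcal I(\vartheta)\Omega+r\partial_r(\cdots),\qquad \mathcal I\in\mathbb C[\vartheta]((\delta)).\tag{10}$$

The functional $\Phi_k$ kills the image of $r\partial_r$ and satisfies $\Phi_k\circ\vartheta=(2k-1)\mu\,\Phi_k$. Applying it to (10) gives
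$$W_{2k-1}=(2M)^{-k}L_0^{2k-1}\,\mathcal I\big((2k-1)\mu\big).\tag{11}$$
For $k=0$ this reads $\mathcal I(-\mu)=L_0$.

We also have $\mathcal I(0)=L$. To see this, set $z=0$ and apply the functional $\sigma^{j-1/2}e^{-\sigma}\mapsto(-\frac12)_j$. It kills the images of both $\vartheta$ and $r\partial_r$. At $z=0$, $K$ is the Bessel heat kernel of $(L^2-\frac14)/x^2$, whose Mellin transform is
$$\int_0^\infty X^nf\,\frac{dX}X=\frac{\Gamma(n-\frac12)\Gamma(L+1-n)}{\Gamma(L+n)}.$$
Expanding at large $L$, continuing to $n=0$ and dividing by $\Gamma(-\frac12)$ gives $L$. Consequently
$$\mathcal I=\sqrt M\big(P+t(1+\vartheta/\mu)\big)+\vartheta(\vartheta+\mu)\,\mathcal P(\vartheta),\qquad \mathcal P\in\mathbb C[\vartheta]((\delta)).\tag{12}$$

**Proposition 12.** The series $F_k(\lambda,t)=W_{2k-1}(L,\tau_\lambda)$ form a Bethe family.

*Proof.* Integrate (10) against $dr/r$ by the same termwise Gaussian rule at $r=1$. This integrates the same series as in the first computation, with rescaled variables. So
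$$\operatorname{Tr}(\varepsilon s)=e^{2\mu s}\,\mathcal I(\vartheta)\gamma(s),\qquad \gamma=\frac1{\sqrt{4\pi}}\int\Omega\,\frac{dr}r=\frac{e^{-2\mu s}}{2\sqrt M\,s}\big(1+O(1/s)\big).$$
The series $\gamma$ depends only on $\alpha$, and $e^{2\mu s}\vartheta^m\gamma$ has exact degree $m-1$ in $s$.

Compare with (9), using (12). The positive powers of $s$ give
$$\mathcal P=\sum_{b\ge1}\varepsilon^be_b\,\mathcal P_b(\vartheta),\tag{13}$$
where $\mathcal P_b$ has exact degree $b-1$ and depends only on $\alpha$. With $e_0=t$, the remaining powers give
$$\varepsilon^{-a}Z_a=c_aP+\sum_{b\ge0}\Theta_{ab}\varepsilon^be_b.$$
The constants depend only on $\alpha$. The leading term of $\gamma$ shows that $c_0=0$, $c_1=1$ and $\Theta_{00}=-1$.

Take $\sum_ac_a\varepsilon^{a-1}u^a$ as a new variable $u$. This changes the $e_b$ by a homogeneous unitriangular substitution and produces a system (3).

Now (11)–(13) give (B1). By interpolation, the values of $\mathcal P$ at $\mu,3\mu,\dots,(2m-1)\mu$ determine $\varepsilon e_1,\dots,\varepsilon^me_m$ linearly modulo $\varepsilon^{m+1}$. This gives (B3). By uniqueness in Proposition 11, $\tau_\lambda$ depends only on $P+t$. This gives (B2). ∎

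### 4.4 Proof of Theorem 1

By (1) and (5), the Bethe families of Propositions 8 and 12 both satisfy the hypotheses of Proposition 3. So they are equal. By (B3), distinct partitions give distinct joint eigenvalues.

Fock and Verma modules are isomorphic for generic momentum, so their joint eigenvalues agree for every momentum. Both sides are algebraic in $L$, and part (a) follows.

For arbitrary $\Delta$, every joint eigenvalue is a limit of generic ones. The coefficients of $\tau$ are polynomials in the eigenvalues, and trivial monodromy passes to limits. This proves the first claim of (b).

For the converse it suffices to show that no monster $(L_*,\tau_*)$ is isolated in the set of all monsters $(L,\tau)$, since the fibres over $L$ are finite.

For each distinct root, choose a corresponding pole, with parameter $d_i$, and a small disc around it. A Darboux step with a singular solution lowers $d_i$ by one. So on this disc the potential is obtained from a holomorphic potential $u_i$ by $d_i$ Darboux steps.

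Now vary the following data, keeping the energies of the steps fixed:

- the number $L$;
- each $u_i$, in the Banach space of absolutely convergent power series on its disc;
- the $\sum d_i$ solutions used in the steps, up to scale.

This produces monodromy-free potentials on the discs. Their poles define a polynomial $\tau$, which depends holomorphically on the data. Require that these potentials equal $V_{L,\tau}$. The differences are holomorphic on the discs, so this is an equation in the same Banach spaces.

Each step has the form $V\mapsto-V+2w^2+2E$. The function $w$ solves a Riccati equation, so on the boundary circle it is one derivative smoother than $V$. Hence the differential in $u_i$ is $(-1)^{d_i}$ plus a compact operator.

The equation is therefore Fredholm of index $1+\sum d_i$. By Lyapunov–Schmidt reduction, its solution set has dimension at least $1+\sum d_i$ at the given point. The solutions with $(L,\tau)=(L_*,\tau_*)$ have dimension at most $\sum d_i$, because they are recovered from $V_{L_*,\tau_*}$ by solving $\sum d_i$ Riccati equations. So $(L_*,\tau_*)$ is not isolated. ∎

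## 5. The Q-operator

Let $\alpha>1$, so that $0<g<\frac12$. Put $\omega=e^{i\pi g}$.

### 5.1 The two TQ relations

We recall the following from [BLZ1]. The module $\mathcal F_p$ has $J_0=\sqrt Mp$. The vertex operators $V_\pm(u)$ shift $p$ by $\pm g$ and satisfy
$$V_\sigma(u)V_{\sigma'}(u')=\omega^{2\sigma\sigma'}V_{\sigma'}(u')V_\sigma(u)\qquad(u>u').$$
Let $\mathcal J(\sigma_1,\dots,\sigma_m)$ be the integral of $V_{\sigma_1}(u_1)\cdots V_{\sigma_m}(u_m)$ over $2\pi>u_1>\dots>u_m>0$. Then $\mathbf T=2\cos2\pi p+\sum G_n\zeta^{2n}$ and $\mathbf A_+=\sum a_n\zeta^{2n}$, where
$$G_n=\omega^n\big(e^{2\pi ip}\mathcal J(-,+,\dots,-,+)+e^{-2\pi ip}\mathcal J(+,-,\dots,+,-)\big),$$
$$a_n=\sum_{\sigma_1+\dots+\sigma_{2n}=0}\operatorname{tr}(y_{\sigma_1}\cdots y_{\sigma_{2n}})\,\mathcal J(\sigma).$$
Here $y_+y_-=\omega^2y_-y_++\text{const}$. The normalized oscillator trace satisfies $\operatorname{tr}1=1$ and $\operatorname{tr}(xy_+)=e^{4\pi ip}\operatorname{tr}(y_+x)$.

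These operators commute with each other and with the $I_{2k-1}$. They satisfy
$$\mathbf T(\zeta)\mathbf A_+(\zeta)=e^{2\pi ip}\mathbf A_+(\omega\zeta)+e^{-2\pi ip}\mathbf A_+(\zeta/\omega).\tag{14}$$
The reflection $J\mapsto-J$ sends $p$ to $-p$, exchanges $V_+$ and $V_-$, and fixes $\mathbf T$ and all $I_{2k-1}$.

On the differential side we use the standard construction of [DT, BLZ2, BLZ3]. Let $\chi\sim x^{-\alpha/2}\exp(-x^{\alpha+1}/(\alpha+1))$ be the solution decaying at $+\infty$. Put $\chi_j=\omega^{-j/2}\chi(\omega^jx,\omega^{-2j}E)$. Then $\chi_0$ and $\chi_1$ are independent, and
$$\chi_1+\chi_{-1}=C_\tau(E)\chi_0.$$
The multiplier $C_\tau$ is defined near $x=\infty$. So it is holomorphic in $E$, $L^2$ and all monic $\tau$, and it depends only on the potential.

For a monster, let $\psi_+=x^{1/2+L}(1+\cdots)$ be the Frobenius solution at $0$, and let
$$D_\tau(E)=\frac{\operatorname{Wr}(\chi,\psi_+)(E)}{\operatorname{Wr}(\chi,\psi_+)(0)}.$$
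The denominator is nonzero, since otherwise $\chi_1$ would be proportional to $\chi_0$. Taking Wronskians with $\psi_+$ shows that $C_\tau$ and $D_\tau$ satisfy (14) whenever $\psi_+$ exists. In particular $C_\tau(0)=2\cos2\pi p$.

Let $\Sigma_N$ be the normalization of the level $N$ spectral curve over the $\Delta$-line. Let $t_n$ be the eigenvalue of $G_n$, and let $C_n$ be the coefficient of $\zeta^{2n}$ in $C_\tau$. By Theorem 1 and reflection symmetry, both are holomorphic functions on $\Sigma_N$. We must show that $t_n=C_n$.

### 5.2 Two lemmas

**Lemma 13.** As $p\to\infty$ with $\operatorname{Re}p\ge0$, both $t_n$ and $C_n$ are
$$O\big(e^{2\pi|\operatorname{Im}p|}(1+|\operatorname{Im}p|)^{n(2g-1)}\big).$$
On the imaginary axis, $t_1$ and $C_1$ are asymptotic to their values at level zero.

*Proof.* By Cauchy's determinant formula, a matrix element of $G_n$ at a fixed level is a sum of two integrals. Each integrand is a bounded function independent of $p$ times
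$$e^{\pm2ip(\pi-S)}\,\big|\det\big((e^{iu_{2a-1}}-e^{iu_{2b}})^{-1}\big)\big|^{2g},\qquad S=\sum_a(u_{2a-1}-u_{2a}).$$
Both $S$ and $2\pi-S$ are sums of $n$ gaps on the circle.

Expand the determinant, using $2g<1$. Integrate each odd variable with the bound $\int|u-v|^{-2g}e^{-\kappa|u-v'|}du=O(\kappa^{2g-1})$, which is uniform in $v,v'$. This gives the estimate for $t_n$. For $n=1$ and imaginary $p$, the integral concentrates where the two points collide. There the normally ordered factor is the identity, which gives the asymptotics.

For $C_n$, use the ray $\arg x^{M/2}=\arg L\mp\pi/4$, with the sign chosen so that $|\arg x^{M/2}|\le\pi/4$. On it $x^M/L^2$ is imaginary. So the ray stays away from the turning points and, by Lemma 9, from the poles. Also $\operatorname{Re}\sqrt{L^2+x^M}\ge0$ on it.

The Liouville–Green approximations in the variable $\log x$ therefore hold for $\psi_+$ and $\chi$ at $E=0$, with uniform relative error $O(1/L)$. Volterra iteration in $E$ bounds the $n$-th coefficient of $D_\tau$ by
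$$\text{const}\cdot\Big(\int\frac{|x\,dx|}{|L^2+x^M|^{1/2}}\Big)^n=O\big(|L|^{n(2g-1)}\big).$$
The first coefficient is asymptotic to $-\frac12\int x\,dx/\sqrt{L^2+x^M}$, independently of $\tau$. Now apply (14). ∎

**Lemma 14.** For $g$ outside a countable set, the $I_{2m-1}$ have simple joint spectrum on $\mathcal F_p$ whenever $2p\in\mathbb Z+g\mathbb Z$.

*Proof.* Let $g\to0$ with $p$ bounded. This is the classical limit for the field $\sqrt g\,J=\sqrt2\,p+O(\sqrt g)$. Expanding around the constant field gives, on a fixed level,
$$g^mI_{2m-1}=\text{scalar}+g\sum_{r>0}\nu_m(r)J_{-r}J_r+O(g^{3/2}).$$
Here $\nu_m$ is an even polynomial of exact degree $2m-2$, because the $m$-th KdV flow has order $2m-1$. The eigenvalues $\sum_i\lambda_i\nu_m(\lambda_i)$ of the quadratic terms separate partitions. So for each level and each line $2p=k+ng$, only finitely many $g$ are exceptional. ∎

### 5.3 Proof of Theorem 2

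By continuity we may assume that $g$ is irrational and satisfies Lemma 14. Then (14) determines $\mathbf A_+$ from $\mathbf T$, so it suffices to prove $t_n=C_n$. We use induction on $n$ and, for fixed $n$, induction on $N$.

**Step 1: an obstruction.** Let $2p+ng=k$ be an integer. Relation (14) determines $a_1,\dots,a_{n-1}$ from $G_1,\dots,G_{n-1}$. At order $n$ it reads
$$O_n:=\sum_{j=1}^nG_ja_{n-j}=-4\sin(\pi ng)\sin\big(\pi(2p+ng)\big)\,a_n.$$
Thus $O_n$ is $G_n$ plus a polynomial in the earlier $G_j$, whose coefficients depend on $p$ only through $e^{2\pi ip}$. It is proportional to the residue of $a_n$.

Cyclicity of the trace shows that $\operatorname{tr}(y_-^jy_+^j)$ has denominator $\prod_{i\le j}(1-e^{4\pi ip}\omega^{2i})$. So only the term $y_-^ny_+^n$ contributes to the residue. Reordering a word to this form produces a factor $\omega^2$ for each $+$ standing to the left of a $-$. The exchange relation for $V_\pm$ produces the same factors. Hence
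$$O_n=b\,S_-S_+,\qquad S_\pm=\mathcal J(\pm,\dots,\pm)\quad(n\text{ signs}),\tag{15}$$
where the scalar $b$ depends on $p$ only through $e^{2\pi ip}$.

Put $p'=p+ng$. Since $k\in\mathbb Z$, the maps $S_+:\mathcal F_p\to\mathcal F_{p'}$ and $S_-:\mathcal F_{p'}\to\mathcal F_p$ are screening operators on closed cycles [Fe]. They are Virasoro intertwiners for the two realizations $T=\frac12J^2\pm\kappa\partial J$. The $I_{2m-1}$ are even in $J$, so both maps intertwine them.

Apply (15) at $-p'$ and reflect. Since $e^{-2\pi ip'}=e^{2\pi ip}$, the same polynomial $O_n$ in the $G_j$ equals $b\,S_+S_-$ on $\mathcal F_{p'}$.

**Step 2: $t_n=C_n$ at $2p=k-ng$, for every $k\ge1$.** Let $v\in\mathcal F_p$ be an eigenvector of level $N$ with polynomial $\tau$. The corresponding level of $\mathcal F_{p'}$ is $N-nk$.

*First case: some $v'\in\mathcal F_{p'}$ has the same local eigenvalues as $v$.* Then $v$ and $v'$ have the same potential. By Lemma 14, $S_+v\in\mathbb Cv'$ and $S_-v'\in\mathbb Cv$. So $O_n$ has the same eigenvalue on $v$ and on $v'$. The two induction hypotheses give $t_n=C_n$ for $v$.

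*Second case: there is no such $v'$.* Then $S_+v=0$, so $O_nv=0$. We claim that $\tau(0)\ne0$.

Suppose instead that $\tau=z^m\tau'$ with $m\ge1$ and $\tau'(0)\ne0$. Then $\tau'$ is a monster with momentum $p''$, where $p''^2=p^2+mg$. Comparing the values of $C_\tau(0)$, we may take $p''=p+j$ with $j\in\mathbb Z$. Thus $j^2+j(k-ng)=mg$.

As $g$ is irrational, $j=-k$ and $m=nk$, so $p''=-p'$. Theorem 1(b) then supplies a vector $v'$, which is a contradiction. This proves the claim.

The Frobenius solution $\psi_+$ exists at $2p=k-ng$. Indeed, its recursion has denominators $(2a+Mb)\big(2(a-n)+M(b+k)\big)$ with $a,b\ge0$ not both zero, and none of these vanishes. So $D_\tau$ solves (14). The obstruction $O_n$ formed from the $C_j$ is therefore zero as well, and again $t_n=C_n$.

**Step 3: Liouville's theorem.** Put
$$\varrho=(t_n-C_n)\,\Gamma(1-ng+2p)\,\Gamma(1-ng-2p).$$
The product of Gamma functions is a meromorphic function of $\Delta$. Its poles are simple and lie exactly at the points of Step 2. The curve $\Sigma_N$ is unramified there by Lemma 14. So $\varrho$ is holomorphic on $\Sigma_N$.

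For $\operatorname{Re}p\ge0$, away from its poles, the Gamma product is $O\big(e^{-2\pi|\operatorname{Im}p|}|p|^{1-2ng}\big)$. By Lemma 13, the elementary symmetric functions of the branches of $\varrho$ are entire functions of polynomial growth. Hence they are polynomials in $\Delta$.

On the imaginary axis, Lemma 13 gives $\varrho=O(|p|^{1-n})$. For $n=1$ it gives $\varrho=o(1)$, since $t_1=C_1$ at level zero with the stated normalization of $E$ [BLZ2]. So these polynomials vanish, and $\varrho=0$. ∎
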